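\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\Tb}{\overline{T}}
\newcommand{\Homeo}{\textup{Homeo}^+}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title[Finitely generated simple lattice-ordered groups]{Finitely generated simple lattice-ordered groups with property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct lattice-ordered groups which are finitely generated and simple as abstract groups. This settles the lattice-ordered case of Rhemtulla's problem on finitely generated simple orderable groups. The examples have Kazhdan's property (T), and every countable lattice-ordered group is a sublattice subgroup of one of them. The main tool is a closure theorem, proved with Schauder's fixed point theorem, which makes finitely generated groups of bi-Lipschitz homeomorphisms closed under prescribed operations such as the pointwise maximum.
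\end{abstract}

\maketitle

\section{Introduction}

Rhemtulla asked whether a finitely generated simple group can be left orderable (see \cite[Problem 2.14]{BGKM}). Hyde and Lodha showed that it can \cite{HL}. Further examples are due to Matte Bon and Triestino \cite{MT}, and finitely presented ones to Hyde and Lodha \cite{HL2}. Darbinyan and Steenbock then embedded every countable left-ordered group in a finitely generated simple one \cite{DS}. For bi-orderable groups the answer is negative, since a nontrivial finitely generated bi-orderable group maps onto $\Z$.

A third classical class lies between these two. A \emph{lattice-ordered group}, or \emph{$\ell$-group}, is a group with a partial order which is invariant under multiplication on both sides, and in which any two elements have a supremum $f\vee g$ and an infimum $f\wedge g$. The basic example is $\Homeo(\R)$ with the pointwise order. Every bi-ordered group is an $\ell$-group, and every $\ell$-group is left orderable. This article decides Rhemtulla's problem for the intermediate class. We have not seen this case singled out in print, and we know of no earlier answer to it.

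Simple $\ell$-groups have been known for a long time \cite{Ch,Ho2}, and Glass embedded every countable $\ell$-group in a finitely generated $\ell$-simple one \cite{Gl}. In that theorem, however, generation is allowed to use $\vee$ and $\wedge$, and simplicity refers only to convex normal sublattice subgroups. Here both words have their ordinary group theoretic meaning. An \emph{$\ell$-embedding} is an injective homomorphism which preserves $\vee$ and $\wedge$.

\begin{thm}\label{main}
Every countable $\ell$-group admits an $\ell$-embedding into an $\ell$-group $G$ which, as an abstract group, is infinite, finitely generated and simple, and has Kazhdan's property (T). One may take $G$ to be a group of bi-Lipschitz homeomorphisms of $\R$ which is closed under pointwise maxima and minima.
\end{thm}

A countable left orderable group acts faithfully on $\R$, and so lies in a countable $\ell$-group. There are continuum many finitely generated left orderable groups \cite{HL}, while a countable group has only countably many finitely generated subgroups. We obtain the following.

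\begin{cor}
There are continuum many isomorphism types of finitely generated simple groups which admit a lattice order. In particular, a nontrivial $\ell$-group which is finitely generated as a group need not map onto $\Z$.
\end{cor}

The groups in Theorem \ref{main} are Kazhdan groups of homeomorphisms of the line, of the kind asked for in \cite[Question 3]{Na}. The point of the theorem is that this property, as well as simplicity, is compatible with a lattice order. For Thompson-like groups of homeomorphisms of the Cantor set, property (T) was recently established in \cite{FSS}.

The obstacle to a lattice structure is already visible in dyadic piecewise linear groups. If $f(x)=4x-1$ near $\frac13$, then $f\vee 1$ has a break at $\frac13$, and so it is not dyadic. Any countable set of missing elements can be stored in one new generator. But the new generator produces new words, whose maxima with the identity are again missing, and iterating loses finite generation. We shall instead find a generator which stores the maxima of all words \emph{in itself}.

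To state this precisely, let $\B$ be the group of compactly supported bi-Lipschitz homeomorphisms of $\R$. For a compact interval $I$ and $M\geq 1$, let $\B(I,M)$ be the set of $f\in\B$ which are supported in $I$ and satisfy
$$M^{-1}\leq \frac{f(y)-f(x)}{y-x}\leq M\qquad\text{for all }x<y.$$
This is a compact convex set for the uniform norm. Let $F_c\leq\B$ be the subgroup of piecewise linear maps with finitely many breakpoints, all dyadic, and with slopes in $2^{\Z}$.

\begin{thm}\label{closure}
Let $D_0$ be a compact interval and $\K=\B(D_0,2)$. For each $j\in\mathbf{N}$ let $\Phi_j:\K\to\B(I_j,M_j)$ be a continuous map. Then there is an $a\in\K$ such that
$$\Phi_j(a)\in\langle F_c,a\rangle\qquad\text{for all }j.$$
\end{thm}

Several ingredients of our proofs are known. Storing a sequence of homeomorphisms on disjoint intervals and recovering it by commutators is a standard device \cite{CF,LM}, which rests on the infinite products of Anderson and Mather \cite{An,Ma}. The passage from a group on an interval to a simple group on the line, by means of an aperiodic labelling, follows \cite{HL,HLNR,MT} and uses Higman's double commutator argument \cite{Hi}. The lifted Thompson group appears as part of the generating set of a simple group in \cite{HLR}. Lemma \ref{mult} is an analogue of the multiplicativity theorems for the infinite symmetric group \cite{Ol}.

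\begin{conv}
Groups act on the left, and $[f,g]=fgf^{-1}g^{-1}$. A homeomorphism is \emph{supported in $A$} if it is the identity outside $A$. Intervals are bounded and nondegenerate, and an interval is \emph{dyadic} if its endpoints lie in $\Z[\frac12]$. For $L\leq\B$ and an open interval $J$, we write $L(J)$ for the group of elements of $L$ supported in some compact subinterval of $J$.
\end{conv}

\section{The local group}

In this section we prove Theorem \ref{closure}, and apply it to produce the group from which $G$ will be assembled.

\subsection{Preliminaries}

For a compact dyadic interval $I$, let $F_I$ be the group of elements of $F_c$ supported in $I$, and put $F=F_{[0,1]}$. Let $z(x)=x+1$, and let $\Tb$ be the group of dyadic piecewise linear homeomorphisms of $\R$ which commute with $z$. This is the lift of Thompson's group $T$. We use the following facts from \cite{CFP}.
\begin{enumerate}
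\item The group $\Tb$ is finitely generated. Each $F_I$ is generated by two elements, and its derived subgroup contains $F_{I'}$ whenever $I'\subset\Int I$.
\item Any two compact dyadic intervals are related by an increasing dyadic piecewise linear homeomorphism. Consequently, an increasing dyadic piecewise linear map defined on finitely many disjoint compact dyadic intervals extends to an element of $F_c$. The extension can be taken in $F_I$ if the domain and the image lie in $\Int I$. There is an extension in $\Tb$ if the domain and the image have diameter less than $1$.
\end{enumerate}

We shall often use infinite products. Suppose that the compact intervals $I_n\subset I$ have disjoint interiors, and that $f_n\in\B(I_n,M)$. Then
\begin{equation}\label{glue}
\prod_n f_n\in\B(I,M).
\end{equation}
To check the inequalities for $x<y$, cut $[x,y]$ at the endpoints of the intervals which contain $x$ and $y$. These endpoints are fixed by the product. Note also that conjugation by an increasing affine map does not change $M$.

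Fix $c\in F_c((0,1))$ such that $c(x)=\frac x2+\frac18$ on $[\frac14,\frac34]$, and put $D=[\frac9{16},\frac{11}{16}]$. The intervals $c^n(D)$, $n\geq0$, are pairwise disjoint, they lie in $[\frac14,\frac12]$ for $n\geq1$, and each $c^n$ is affine on $D$. For $f\in\B(D,M)$ define
$$\sigma(f)=\prod_{n\geq0}c^nfc^{-n}.$$
This depends continuously on $f$, and lies in $\B([\frac14,\frac34],M)$ by \eqref{glue}. We have
\begin{equation}\label{sigma}
\sigma(f)=f\cdot c\,\sigma(f)\,c^{-1},\qquad\text{that is,}\qquad f=[\sigma(f),c].
\end{equation}

\subsection{The proof of Theorem \ref{closure}}

A word in $a$ has a much larger Lipschitz constant than $a$, so it cannot be stored in $a$ directly. The next lemma removes this difficulty.

\begin{lem}\label{factor}
For each $M$ there are an integer $N$ and continuous maps $b_1,\dots,b_N:\B(D,M)\to\B(D,2)$ such that $f=b_N(f)\cdots b_1(f)$ for all $f$.
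\end{lem}

\begin{proof}
Take $N\geq2M^2$. Put $f_t=(1-t)\,\mathrm{id}+tf$ and $b_i(f)=f_{i/N}\circ f_{(i-1)/N}^{-1}$. These maps are supported in $D$ and depend continuously on $f$. If $q$ is the difference quotient of $f$ on an interval, then that of $f_t$ is $q_t=1-t+tq\geq M^{-1}$. The difference quotients of $b_i(f)$ therefore have the form
$$\frac{q_{t+1/N}}{q_t}=1+\frac{q-1}{Nq_t},$$
and they differ from $1$ by at most $M^2/N\leq\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closure}]
After conjugating each $\Phi_j$ by a fixed element of $F_c$ and enlarging $M_j$, we may assume that $I_j=D$. By Lemma \ref{factor}, each $\Phi_j$ is then a finite product of continuous maps $\K\to\B(D,2)$. List all these factors, for all $j$, as $\beta_1,\beta_2,\dots$. It suffices to find $a\in\K$ with $\beta_n(a)\in\langle F_c,a\rangle$ for every $n$.

Choose increasing dyadic affine maps $\phi_n$ such that the intervals $\phi_n([0,1])$ are pairwise disjoint and lie in $D_0$. Define
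$$\Psi(a)=\prod_n\phi_n\,\sigma(\beta_n(a))\,\phi_n^{-1}\qquad(a\in\K).$$
By \eqref{glue}, $\Psi$ maps $\K$ to itself. It is continuous, because each factor is continuous and the lengths of the intervals $\phi_n([0,1])$ tend to zero. Schauder's theorem gives an $a\in\K$ with $\Psi(a)=a$.

The element $c_n=\phi_nc\phi_n^{-1}$ lies in $F_c$ and is supported in $\phi_n([0,1])$. By \eqref{sigma},
$$[a,c_n]=\phi_n\,[\sigma(\beta_n(a)),c]\,\phi_n^{-1}=\phi_n\,\beta_n(a)\,\phi_n^{-1}.$$
Since $\phi_n$ agrees on $[0,1]$ with an element of $F_c$, it follows that $\beta_n(a)\in\langle F_c,a\rangle$.
\end{proof}

From now on we fix an open dyadic interval $J_0$ with $\overline{J_0}\subset\Int D$, and a compact interval $D_0\subset J_0$.

\begin{prop}\label{local}
For each countable set $E\subset\B$ there is a group $L\leq\B$, containing $F_c$ and $E$, with the following properties.
\begin{enumerate}
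\item $L$ is closed under $\vee$ and $\wedge$.
\item If $f\in L(\Int D)$, then $\sigma(f)\in L$.
\item $L(J)$ is perfect for every open dyadic interval $J$.
\item There is a finite set $S\subset L(\Int D)$ with $L(J_0)\leq\langle S\rangle$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $W$ be a word in a variable $x^{\pm1}$ and elements of $F_c$. Substitution defines a continuous map $a\mapsto W(a)$ from $\K$ to some $\B(I,M)$. Apply Theorem \ref{closure} to the following countable family of maps:
\begin{itemize}
\item the constant maps with values in $E$;
\item the maps $a\mapsto W(a)\vee1$, for all words $W$;
\item the maps $a\mapsto\sigma(W(a))$, for those words $W$ such that every element of $W(\K)$ is supported in $D$.
\end{itemize}
Let $a$ be the resulting element, and put $L=\langle F_c,a\rangle$. Then $E\subset L$. Part (1) follows from the identities $f\vee g=(fg^{-1}\vee1)g$ and $f\wedge g=(f^{-1}\vee g^{-1})^{-1}$.

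For (2), write $f=W(a)$, and let $I$ be a compact interval supporting all elements of $W(\K)$. Choose $k\in F_c$ which is the identity on the support of $f$ and maps $I$ into $D$. The word $kWk^{-1}$ is of the third type above, and its value at $a$ is $f$.

For (3), we may conjugate by $F_c$ and assume that $J=(0,1)$. Every element of $L(J)$ is conjugate in $L(J)$ to some $f\in L(\Int D)$. By (2) and \eqref{sigma}, $f$ is a commutator of two elements of $L(J)$.

For (4), let $S$ consist of $a$ and two generators of $F_{\overline{J_0}}$. Suppose that $f=W(a)\in L(J_0)$. Choose $k\in F_c$ which is the identity on $D_0$ and on the support of $f$, and which maps the supports of the $F_c$-letters of $W$ into $J_0$. Conjugation by $k$ fixes $f$ and $a$, and sends the other letters into $F_{\overline{J_0}}$. Hence $f\in\langle S\rangle$.
\end{proof}

\section{The simple group}

Throughout this section $L$ is a group as in Proposition \ref{local}, and $L_0=L((0,1))$.

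\subsection{Preliminaries}

Fix a sequence $\omega:\Z\to\{0,1\}$ which is not periodic, and in which every finite block that occurs does so with bounded gaps. A Sturmian sequence will do. Call $U\subset\Z$ \emph{local} if, for some $r$, membership of $n$ in $U$ depends only on the block $\omega(n-r),\dots,\omega(n+r)$. The local sets form the Boolean algebra generated by the translates of $U_1=\omega^{-1}(1)$. They have two further properties.
\begin{enumerate}
\item[(a)] Finitely many translates of any nonempty local set cover $\Z$.
\item[(b)] Given $n\in\Z$ and $R>0$, there is a local set containing $n$ whose distinct elements differ by more than $R$.
\end{enumerate}
The first is the bounded gap condition. If the second failed, then for some $0<d\leq R$ arbitrarily long blocks centred at $n$ would have period $d$, and $\omega$ would be periodic.

\begin{defn}\label{defG}
Let $G_L$ be the set of $f\in\Homeo(\R)$ satisfying the following.
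\begin{enumerate}
\item On each compact interval, $f$ agrees with an element of $L$.
\item There is a finite partition of $\Z$ into local sets such that the function $x\mapsto f(n+x)-n$ on $[0,1]$ depends only on the part containing $n$.
\end{enumerate}
\end{defn}

Each such $f$ is bi-Lipschitz and has bounded displacement. Thus the restriction of $fg$ or $f^{-1}$ to $[n,n+1]$ is determined by the restrictions of $f$ and $g$ to a bounded neighbourhood of $n$. It follows that $G_L$ is a group. It is countable and contains $\Tb$. By Proposition \ref{local}(1) it is closed under $\vee$ and $\wedge$, so it is an $\ell$-group.

If $h\in L$ is supported in $[0,1]$ and $U$ is local, put
$$h_U=\prod_{n\in U}z^nhz^{-n}.$$
Each factor lies in $L$, since $z^n$ agrees on $[0,1]$ with an element of $F_c$. Hence $h_U\in G_L$. The map $h\mapsto h_U$ is a homomorphism preserving $\vee$ and $\wedge$, and $h_\Z\in\Tb$ when $h\in F$. Moreover,
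\begin{equation}\label{rules}
[h_U,h'_V]=[h,h']_{U\cap V},\qquad zh_Uz^{-1}=h_{U+1},\qquad h_{U\sqcup V}=h_Uh_V.
\end{equation}

\subsection{Finite generation and simplicity}

The lattice operations provide the fragmentation that we need.

\begin{lem}\label{frag}
Every element of $G_L$ is a product of $\Tb$-conjugates of elements $h_U$, where $h\in L_0$ and $U$ is local.
\end{lem}

\begin{proof}
Since $f=(f\vee1)(f^{-1}\vee1)^{-1}$, it suffices to treat $f\geq1$. Choose $g\in F_c((0,1))$ with $g\geq1$ and $g(\frac18)\geq\frac34$. Put $g_1=g_\Z$, and let $g_2$ be the conjugate of $g_1$ by the translation by $\frac12$. Then $g_2g_1\geq1$ commutes with $z$ and has no fixed point. As $f$ has bounded displacement, $f\leq(g_2g_1)^m$ for some $m$.

Recall the Riesz decomposition. If $u,v\geq1$ and $1\leq f\leq uv$, then
$$f=(f\wedge u)(1\vee u^{-1}f),\qquad 1\leq f\wedge u\leq u,\qquad 1\leq 1\vee u^{-1}f\leq v.$$
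By induction, $f$ is a product of elements of $G_L$ each of which lies between $1$ and $g_1$, or between $1$ and $g_2$. After a conjugation in $\Tb$, we are reduced to the case $1\leq f\leq g_1$.

For $n\in\Z$, choose $h\in L$ which agrees with $z^{-n}fz^n$ on $[0,1]$. The element $h_n=(h\vee1)\wedge g$ lies in $L_0$, and it still agrees with $z^{-n}fz^n$ on $[0,1]$. By Definition \ref{defG}(2), the map $n\mapsto h_n$ is constant on the parts of a finite partition into local sets. So $f$ is a finite product of elements of the required form.
\end{proof}

\begin{prop}\label{fg}
The group $G_L$ is generated by $\Tb$ and the finite set
$$X=\{w_\Z,\ w_{U_1}\mid w\in S\}.$$
In particular, it is finitely generated.
\end{prop}

\begin{proof}
Let $\mathcal U$ be the family of local sets $U$ such that $h_U\in\langle\Tb,X\rangle$ for all $h\in L_0$. Every element of $L_0$ is conjugate by an element of $F$ into $L(J_0)\leq\langle S\rangle$. Therefore $\Z$ and $U_1$ belong to $\mathcal U$. By \eqref{rules}, $\mathcal U$ is closed under translations and complements. It is also closed under intersections, because $L_0$ is perfect. Thus $\mathcal U$ contains every local set, and Lemma \ref{frag} applies.
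\end{proof}

\begin{prop}\label{simple}
The group $G_L$ is simple.
\end{prop}

\begin{proof}
Let $N$ be a normal subgroup containing an element $f\neq1$. Choose $n\in\Z$ and an open dyadic interval $J\subset(0,1)$ such that $f(n+J)$ is disjoint from $n+J$. Let $R$ bound the displacement of $f$. By (b), there is a local set $U\ni n$ whose distinct elements differ by more than $R+1$, and which lies in a single part of the partition associated with $f$. Then $f(U+J)$ is disjoint from $U+J$.

Let $h,h'\in L(J)$. The element $fh_U^{-1}f^{-1}$ is supported in $f(U+J)$, so it commutes with $h_U$ and $h'_U$. Hence
$$[h,h']_U=[[h_U,f],h'_U]\in N.$$
Since $L(J)$ is perfect, $h_U\in N$ for all $h\in L(J)$. Conjugating by elements $k_\Z$ with $k\in F$, we obtain the same for all $h\in L_0$.

By \eqref{rules} and the perfectness of $L_0$, the group $N$ contains $h_V$ whenever $h\in L_0$ and $V$ is a local subset of a translate of $U$. By (a), every local set is a finite disjoint union of such sets $V$. Lemma \ref{frag} now gives $N=G_L$.
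\end{proof}

\section{Property (T)}

It remains to choose the set $E$ in Proposition \ref{local} so that $G_L$ is a Kazhdan group which contains a given $\ell$-group.

\subsection{Preliminaries}

Let $\Gamma$ be a countable group with generators $\gamma_1,\gamma_2,\dots$. Give $\gamma_i^{\pm1}$ length $i$, and let $|\cdot|$ be the resulting word length. At most $3^n$ elements have length $n$. Hence there is a probability vector $m$ on $\Gamma$ proportional to $4^{-|\gamma|}$, and it satisfies
\begin{equation}\label{weights}
4^{-|g|}\leq\frac{m(g\gamma)}{m(\gamma)}\leq4^{|g|}\qquad(g,\gamma\in\Gamma).
\end{equation}
The following lemma combines Holland's theorem with an argument of Deroin, Kleptsyn and Navas \cite{DKN}.

\begin{lem}\label{holland}
Every countable $\ell$-group $H$ admits an $\ell$-embedding into the group of elements of $\B$ supported in $[0,1]$.
\end{lem}

\begin{proof}
By \cite{Ho1}, $H$ admits an $\ell$-embedding into the automorphism group of a totally ordered set $\Omega$, with the pointwise order. Restricting to a countable invariant subset on which the action is faithful, we may assume that $\Omega$ is countable and nonempty. The lexicographic product $\Omega\times\Q$ is order isomorphic to $\Q\cap(0,1)$. The action on the first coordinate thus extends to an $\ell$-embedding $H\to\Homeo[0,1]$.

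The probability measure $\nu=\sum_h m(h)\,h_*\mathrm{Leb}$ has full support and no atoms. By \eqref{weights}, $g_*\nu\leq4^{|g|}\nu$ for all $g\in H$. Conjugation by $x\mapsto\nu([0,x])$ therefore makes the action bi-Lipschitz, and it preserves maxima and minima.
\end{proof}

Let $\Lambda=\Z^2\rtimes\Delta$, where $\Delta$ is a free subgroup of finite index in $\mathrm{SL}_2(\Z)$. The pair $(\Lambda,\Z^2)$ has relative property (T): every unitary representation of $\Lambda$ with almost invariant vectors has a nonzero $\Z^2$-invariant vector. For $\mathrm{SL}_2(\Z)$ in place of $\Delta$ this is \cite[Theorem 4.2.2]{BHV}, and it passes to $\Delta$ by inducing representations.

The group $\Lambda$ is an extension of left orderable groups, so it has a left-invariant order. With $m$ as above for $\Gamma=\Lambda$, let $I_\lambda\subset[0,1]$ be the closed interval of length $m(\lambda)$ with left endpoint $\sum_{\mu<\lambda}m(\mu)$. These intervals have disjoint interiors, and their union has full measure. Let $g\in\Lambda$ act on $[0,1]$ as the primitive, vanishing at $0$, of the function equal to $m(g\lambda)/m(\lambda)$ on $I_\lambda$. Then $g$ maps $I_\lambda$ \emph{affinely} onto $I_{g\lambda}$, and it is bi-Lipschitz by \eqref{weights}. In this way we regard $\Lambda$ as a subgroup of $\B$ supported in $[0,1]$. We write $e_1,e_2$ for the standard generators of $\Z^2\leq\Lambda$.

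Let $I_*$ be the interval indexed by the identity of $\Lambda$. Choose a compact dyadic interval $K\subset\Int I_*$, and an element $y\in F$ supported in $I_*$ with $y(K)\cap K=\emptyset$. Let $s_1,s_2$ generate $F_K$, and put
$$S_0=\{1,s_1,s_2,s_1s_2\},\qquad t_s=[s,y]\quad(s\in S_0).$$

\begin{lem}\label{containsF}
The group $\langle t_s\mid s\in S_0\rangle$ contains $F_{K'}$ for some compact dyadic interval $K'\subset(0,1)$.
\end{lem}

\begin{proof}
Identify $F_K\times yF_Ky^{-1}$ with $F_K\times F_K$. Then $t_s=(s,s^{-1})$, and
$$t_{s_1}t_{s_2}t_{s_1s_2}^{-1}=(1,s_1^{-1}s_2^{-1}s_1s_2).$$
Our group projects onto the second factor, so it contains the derived subgroup of that factor. Any $K'\subset\Int y(K)$ will therefore do.
\end{proof}

List all finite sequences in $S_0$ as $(s_{k,0},\dots,s_{k,N_k-1})$, $k\geq0$. Define
$$u=\prod_{k\geq0}\ \prod_{0\leq j<N_k}(e_1^je_2^k)\,s_{k,j}\,(e_1^je_2^k)^{-1},\qquad Y=\prod_{j\geq0}e_1^jye_1^{-j}.$$
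In each product, the factors are affine copies of finitely many maps, supported in distinct intervals $I_\lambda$. Hence $u,Y\in\B$ by \eqref{glue}. Comparing the two sides on each $I_\lambda$, we find that
\begin{equation}\label{masks}
[e_2^{-k}ue_2^k,\,Y]=\prod_{0\leq j<N_k}e_1^j\,t_{s_{k,j}}\,e_1^{-j}.
\end{equation}

\subsection{The proof of Theorem \ref{main}}

Everything now rests on the following statement.

\begin{prop}\label{kazhdan}
Let $L$ be as in Proposition \ref{local}. If $L$ contains $\Lambda$, $u$ and $Y$, then $G_L$ has property (T).
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Realise the given $\ell$-group $H$ in $\B$ as in Lemma \ref{holland}. Apply Proposition \ref{local} with $E=H\cup\Lambda\cup\{u,Y\}$, and put $G=G_L$. The map $h\mapsto h_\Z$ is an $\ell$-embedding of $H$ into $G$. The group $G$ contains $\Tb$, so it is infinite. It has the remaining properties by Propositions \ref{fg}, \ref{simple} and \ref{kazhdan}.
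\end{proof}

We turn to Proposition \ref{kazhdan}. Fix a unitary representation of $G_L$ on a Hilbert space $\Hi$, and unit vectors $v_i$ such that $\|gv_i-v_i\|\to0$ for every $g\in G_L$. We must find a nonzero invariant vector. Call a set $\Sigma\subset G_L$ \emph{tame} if
$$\sup_{g\in\Sigma}\|gv_i-v_i\|\longrightarrow0.$$
Finite sets are tame, and so are subsets and finite products of tame sets. A subgroup is tame if and only if the distance from $v_i$ to its space of fixed vectors tends to zero. For the forward implication, take the vector of least norm in the closed convex hull of the orbit of $v_i$.

For a compact dyadic interval $I$ of length less than $1$, let $C(I)$ be the pointwise stabiliser of $I$ in $\Tb$.

\begin{lem}\label{tame}
Each group $C(I)$ is tame.
\end{lem}

\begin{proof}
In this proof we identify each $h\in L$ supported in $[0,1]$ with $h_\Z\in G_L$.

The orthogonal complement of the space of $\Z^2$-fixed vectors is $\Lambda$-invariant. By relative property (T), the projection of $v_i$ to this complement tends to zero. So $\Z^2$ is tame. Write $t_{s,j}=e_1^jt_se_1^{-j}$, and let $\Sigma$ be the set of all products $\prod_{0\leq j<N}t_{r_j,j}$, where $N\geq0$ and $r_j\in S_0$. Factors with different indices $j$ commute. By \eqref{masks}, $\Sigma$ is tame.

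Fix $i$, and put $v=v_i$ and $\delta=\sup\{\|gv-v\|\mid g\in\Sigma\cup\Z^2\}$. Define
$$\xi_0=v,\qquad \xi_{j+1}=\frac14\sum_{s\in S_0}t_{s,j}\,\xi_j.$$
Each $\xi_j$ is a convex combination of vectors in $\Sigma v$, so $\|\xi_j-v\|\leq\delta$. Moreover,
$$\frac14\sum_{s\in S_0}\|t_{s,j}\xi_j-\xi_{j+1}\|^2=\|\xi_j\|^2-\|\xi_{j+1}\|^2,$$
and the right side tends to zero, being the general term of a convergent series. One of the $t_{s,j}$ is the identity. Hence $\|t_{s,j}\xi_j-\xi_j\|\to0$ for every $s\in S_0$.

The vectors $\eta_j=e_1^{-j}\xi_j$ thus satisfy $\|\eta_j-v\|\leq2\delta$ and $\|t_s\eta_j-\eta_j\|\to0$. A weak limit point of this sequence is fixed by every $t_s$, and lies within $2\delta$ of $v$. Since $\delta\to0$ as $i\to\infty$, the group $\langle t_s\mid s\in S_0\rangle$ is tame. By Lemma \ref{containsF}, so is the periodic copy of $F_{K'}$. Finally, $C(I)$ is conjugate in $\Tb$ to this copy, by an element which takes a gap of $I+\Z$ onto $\Int K'$.
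\end{proof}

Let $P$ be the orthogonal projection of $\Hi$ onto the space of $\Tb$-fixed vectors.

\begin{lem}\label{orth}
Let $I,I'$ be compact dyadic intervals such that $I+\Z$ and $I'+\Z$ are disjoint. If $\xi$ is fixed by $C(I)$ and $\eta$ is fixed by $C(I')$, then $\langle\xi,\eta\rangle=\langle P\xi,P\eta\rangle$.
\end{lem}

\begin{proof}
For compact intervals $A,B$, write $A\prec B$ if
$$\max A<\min B\qquad\text{and}\qquad\max B<\min A+1.$$
Replacing $I'$ by an integer translate, we may assume that $I\prec I'$.

Suppose that $k,k',l,l'\in\Tb$ satisfy $kI\prec k'I'$ and $lI\prec l'I'$. There is a $g\in\Tb$ such that $gk=l$ on $I$ and $gk'=l'$ on $I'$. Then $gk\xi=l\xi$ and $gk'\eta=l'\eta$. Consequently,
\begin{equation}\label{const}
\langle k\xi,k'\eta\rangle=\langle\xi,\eta\rangle\qquad\text{whenever }kI\prec k'I'.
\end{equation}
The same argument shows that $\operatorname{Re}\langle k\xi,k'\xi\rangle$ takes a single value $\alpha$ on all pairs with $kI\prec k'I$.

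Let $A$ be a compact interval of length less than $1$. An \emph{$n$-average in $A$} is a vector $\frac1n\sum_{j=1}^nk_j\xi$, where $k_j\in\Tb$ and the intervals $k_jI$ are pairwise disjoint and lie in $A$. These exist for every $n$, and their squared norm is $\alpha+(\|\xi\|^2-\alpha)/n$. If $A\prec B$, and $\zeta,\zeta'$ are an $n$-average in $A$ and an $n'$-average in $B$, then $\operatorname{Re}\langle\zeta,\zeta'\rangle=\alpha$. Hence
$$\|\zeta-\zeta'\|^2=(\|\xi\|^2-\alpha)\Big(\frac1n+\frac1{n'}\Big).$$
It follows that the $n$-averages in $A$ converge as $n\to\infty$, regardless of the choices, to a vector $\xi_A$, and that $\xi_A=\xi_B$ when $A\prec B$.

Any two compact intervals of length less than $1$ are joined by a finite chain in which consecutive terms are related by $\prec$ in one order or the other. So $\xi_A$ does not depend on $A$. Since $g\xi_A=\xi_{gA}$ for $g\in\Tb$, this vector is $\Tb$-fixed. Every average has the same image under $P$ as $\xi$, and therefore $\xi_A=P\xi$.

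Now take $A=I$. By \eqref{const}, every average in $I$ has inner product $\langle\xi,\eta\rangle$ with $\eta$. Passing to the limit gives $\langle\xi,\eta\rangle=\langle P\xi,\eta\rangle=\langle P\xi,P\eta\rangle$.
\end{proof}

Call $g\in G_L$ \emph{small} if it is supported in $I+\Z$ for a compact dyadic interval $I$ of length less than $1$. For $g\in G_L$, let $\Theta(g)$ be the contraction $\xi\mapsto Pg\xi$ of the space $P\Hi$. Note that $\Theta(kgk^{-1})=\Theta(g)$ for all $k\in\Tb$.

\begin{lem}\label{mult}
Let $I,I'$ be as in Lemma \ref{orth}. If $g$ is supported in $I+\Z$ and $g'$ is supported in $I'+\Z$, then $\Theta(gg')=\Theta(g)\Theta(g')$. The operators associated with any two small elements commute.
\end{lem}

\begin{proof}
Let $\xi,\xi'\in P\Hi$. Since $g$ commutes with $C(I)$, the vector $g^{-1}\xi$ is fixed by $C(I)$. Likewise $g'\xi'$ is fixed by $C(I')$. By Lemma \ref{orth},
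$$\langle gg'\xi',\xi\rangle=\langle g'\xi',g^{-1}\xi\rangle=\langle Pg'\xi',Pg^{-1}\xi\rangle=\langle\Theta(g)\Theta(g')\xi',\xi\rangle.$$
This is the first assertion. Given two small elements, we can conjugate one of them by an element of $\Tb$ so that the first assertion applies. The two elements then commute, which gives the second assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{kazhdan}]
Fix $I,I'$ as in Lemma \ref{orth}. By Lemma \ref{tame}, there are vectors $\xi_i$ fixed by $C(I)$ and $\eta_i$ fixed by $C(I')$ whose distances to $v_i$ tend to zero. Then
$$\langle P\xi_i,P\eta_i\rangle=\langle\xi_i,\eta_i\rangle\longrightarrow1,$$
and so $\|Pv_i-v_i\|\to0$.

Let $g=w_U$ belong to the finite set $X$ of Proposition \ref{fg}. By Proposition \ref{local}(2), the element $\widehat g=\sigma(w)_U$ lies in $G_L$, and it is small. By \eqref{sigma},
$$\widehat g=g\cdot c_\Z\,\widehat g\,c_\Z^{-1}.$$
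The two factors are supported in the disjoint sets $D+\Z$ and $[\frac14,\frac12]+\Z$, and $c_\Z\in\Tb$. Lemma \ref{mult} gives
$$\Theta(\widehat g)=\Theta(g)\,\Theta(\widehat g).$$
Thus every $\eta$ in the image of $\Theta(\widehat g)$ satisfies $Pg\eta=\eta$. Since $\|g\eta\|=\|\eta\|$, this forces $g\eta=\eta$.

The operators $\Theta(\widehat g)$, $g\in X$, commute. The image of their product $Q$ is therefore fixed by $X$ and by $\Tb$, and hence by $G_L$. Finally, as these operators are contractions,
$$\|QPv_i-Pv_i\|\leq\sum_{g\in X}\|\widehat g\,Pv_i-Pv_i\|\longrightarrow0.$$
For large $i$, the vector $QPv_i$ is a nonzero invariant vector.
\end{proof}

\end{document}
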